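\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\ft}{\mathfrak t}
\newcommand{\CA}{\mathcal A}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CY}{\mathcal Y}
\newcommand{\BF}{\mathbb F}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ad}{ad}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

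\begin{document}

\title[Ordinary spectral curves and divisors]{Ordinary spectral curves, and ordinary divisors on varieties with trivial canonical bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Fix a smooth variety in characteristic $p$ and a linear system on it. The problem studied in this paper is whether the general member is \emph{ordinary}, as far as the ambient variety allows.

For complete intersections in projective space the answer is positive. Koblitz \cite{Ko} proved that the Hasse--Witt matrix is generically invertible (see also Adolphson/Sperber \cite{AS}), and Illusie \cite{Il} proved ordinarity. For abelian covers of a general curve or of $\BP^1$ there are results by Nakajima \cite{Na}, Bouw \cite{Bo}, Ozman/Pries \cite{OP} and Blache \cite{Bl}. Zhu \cite{Zh} treats some one-parameter hyperelliptic families for large $p$. On the other hand, Raynaud \cite{Ra} showed that the generic curve has non-ordinary \'etale covers, so genericity alone guarantees nothing.

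The positive results rest on monomial coordinates or on degenerating the base curve. Neither is available for an ambient variety that is fixed and arbitrary within its moduli space. We treat such ambient varieties when the canonical bundle is trivial, and we do not assume that the linear system has large degree. The main examples are the cotangent bundle of a curve, K3 surfaces, abelian varieties and Calabi--Yau varieties. For the surfaces among them, the question is whether the general fiber of the Hitchin system or of the Beauville--Mukai system is ordinary. We have not found an answer in the literature.

We begin with the Hitchin system. Let $C$ be a smooth projective connected curve of genus $g\geq2$, with canonical bundle $K$. Let $G$ be a reductive group with Weyl group $W$, cocharacter lattice $X_*$ and degrees $d_i$. A point $a$ of the Hitchin base $\CA=\bigoplus_i H^0(C,K^{d_i})$ defines a $W$-cover $Y_a\to C$, the \emph{cameral curve}, cf.\ section \ref{s.cameral}. For general $a$, the abelian variety
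$$P_a=\big(\Jac(Y_a)\otimes X_*\big)^{W,0}$$
is, up to isogeny, a component of the Hitchin fiber \cite{Hi,DG}. For $G={\rm GL}_n$ one also has the \emph{spectral curve} $C_a\subset T^*C$, of degree $n$ over $C$.

\begin{theorem}\label{thA}
Let $C$ be any such curve, ordinary or not.

\noindent (i) If $G$ is semisimple and $p\nmid |W|$, then $P_a$ is ordinary for general $a\in\CA$.

\noindent (ii) If $G={\rm GL}_n$ and $p$ is odd, then the general spectral curve $C_a$ has the same $a$-number as $C$. If moreover $p\nmid n$, its Prym variety is ordinary.
\end{theorem}

In (ii) one cannot allow $p=2$. Indeed, by the Deuring--Shafarevich formula, a separable double cover of a non-ordinary curve in characteristic $2$ has a non-ordinary Prym variety. As an application of Theorem \ref{thA}, we show in section \ref{s.indigenous} that Mochizuki's Verschiebung on indigenous bundles is generically \'etale for \emph{every} curve. For the general curve this is contained in \cite{Mo}.

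Next we pass to projective ambient varieties. Here $p$ is arbitrary.

\begin{theorem}\label{thB}
Let $X$ be a smooth projective connected variety of dimension $n\geq2$ which satisfies one of the following conditions.

\noindent (a) $\omega_X$ is trivial and Frobenius is non-zero on $H^n(X,\CO_X)$. For instance, $X$ is an ordinary abelian variety or an ordinary K3 surface.

\noindent (b) $p=2$ and $X$ is Frobenius split.

\noindent Let $L$ be any ample line bundle with $|L|\neq\emptyset$. Then for general $Y\in|L|$, Frobenius is bijective on $H^i(Y,\CO_Y)$ for all $i$. In particular, if $n\leq3$ and $Y$ is smooth, then $Y$ is ordinary.
\end{theorem}

For K3 surfaces of arbitrary height, including the supersingular ones, we prove the following.

\begin{theorem}\label{thC}
For each $g\geq3$ there is a constant $p_0(g)$ such that, if $p>p_0(g)$, the general hyperplane section of every smooth K3 surface of degree $2g-2$ in $\BP^g$ is ordinary.
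\end{theorem}

Some condition on $p$ is necessary here, cf.\ Remark \ref{fermat}. However, this is the one case where our answer is incomplete: we give no explicit value of $p_0(g)$, and we do not classify the exceptions among non-ordinary K3 surfaces in small characteristic.

Let us indicate the methods. For Theorem \ref{thA} we keep $C$ fixed and degenerate $Y_a$ to a union of copies of $C$. If $C$ is not ordinary, the limit has too many exact differentials, and we show by residue computations that the extra ones do not survive smoothing. The first-order obstruction is a counterpart of the classical degeneration formula for period matrices \cite[Ch.~III]{Fa}, and we analyze it with the maximal rank argument of Flanders \cite{Fl}. If $C$ is superspecial, a second-order obstruction is needed as well. Theorem \ref{thB} follows from a lemma of Wiebe \cite{Wi}, which computes one coefficient of the Hasse--Witt determinant. Theorem \ref{thC} uses the differential equation satisfied by the Hasse invariant, an idea due to Igusa and Katz \cite{Ig,Ka}.

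\medskip

\noindent{\bf Notation.} The ground field $k$ is algebraically closed of characteristic $p>0$. ``General'' means ``in a suitable dense open subset''. In sections \ref{s.exact}--\ref{s.hitchin} and \ref{s.indigenous} the prime $p$ is odd, and $C$, $g$, $K$ are as in Theorem \ref{thA}.

\section{Exact differentials on a curve}\label{s.exact}

In this section we study a family of symmetric bilinear forms on the exact differentials of $C$. They will reappear in section \ref{s.hitchin} as obstructions.

A rational differential $\varphi\,dz$ on a smooth curve over a field of characteristic $p$ is called \emph{exact} if $\partial_z^{p-1}\varphi=0$. This is a linear condition. Over a perfect field it means that the Cartier operator kills the differential, or equivalently that it is of the form $dw$. We denote by $B\subset H^0(C,K)$ the space of exact regular differentials on $C$. Its dimension is the $a$-number of $C$. The curve is ordinary if $B=0$, and superspecial if $B=H^0(C,K)$.

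\begin{lemma}\label{residue}
Let $\psi\in B$, and let $\phi$ be an exact rational differential on $C$. For each $x\in C$ choose $u_x\in\widehat\CO_{C,x}$ with $du_x=\psi$. Then $\sum_x\Res_x(u_x\phi)=0$.
\end{lemma}

\begin{proof}
Write $\psi=du$ and $\phi=dw$ with rational functions $u,w$. Then $u-u_x=v_x^p$ for a Laurent series $v_x$, and $v_x^p\phi=d(v_x^pw)$ has no residue. Now apply the residue theorem to $u\phi$.
\end{proof}

\begin{lemma}\label{rank}
Let $Q,Q'$ be symmetric bilinear forms on a finite-dimensional $k$-vector space, and let $N$ be the radical of $Q$. For general $t\in k$,
$$\rk(Q+tQ')\geq\rk Q+\rk(Q'|_N).$$
\end{lemma}

\begin{proof}
Choose a complement $E$ of $N$, and a subspace $N'\subset N$ of dimension $\rk(Q'|_N)$ on which $Q'$ is non-degenerate. The determinant of $Q+tQ'$ on $E\oplus N'$ has lowest term $\det(Q|_E)\det(Q'|_{N'})\,t^{\dim N'}$.
\end{proof}

Let $\theta\in H^0(C,K)$ have reduced divisor $Z$. Put
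$$\Sigma(\theta)=\Big\{S\in k^Z\ \Big|\ \sum_{x\in Z}S_x=0\Big\},\qquad
Q_S(\eta,\psi)=\sum_{x\in Z}S_x\Res_x\frac{\eta\psi}{\theta}$$
for $S\in\Sigma(\theta)$ and $\eta,\psi\in H^0(C,K)$. Then $\theta$ lies in the radical of $Q_S$. We call the pair $(\eta,\psi)$ \emph{$\theta$-balanced} if $Q_S(\eta,\psi)=0$ for all $S\in\Sigma(\theta)$. This means that $\Res_x(\eta\psi/\theta)$ is independent of $x\in Z$.

\begin{lemma}\label{balanced}
Let $\eta\notin k\theta$, and suppose that $(\eta,\eta)$ is $\theta$-balanced. Then $g\geq4$, and every $\psi$ such that $(\eta,\psi)$ is $\theta$-balanced lies in $k\eta+k\theta$. For fixed $\theta$, such differentials $\eta$ span only finitely many lines in $H^0(C,K)/k\theta$.
\end{lemma}

\begin{proof}
A regular differential vanishing on $Z$ is a multiple of $\theta$. Hence the common value $\kappa$ of $\Res_x(\eta^2/\theta)$ is non-zero, and $\eta$ has no zero on $Z$. The residue theorem gives $(2g-2)\kappa=0$, so $p\mid g-1$ and $g\geq4$. If $(\eta,\psi)$ is $\theta$-balanced, then $\psi/\eta$ is constant on $Z$, so $\psi\in k\eta+k\theta$. Finally, if we normalize $\kappa=1$, the values of $\eta$ on $Z$ are determined up to signs.
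\end{proof}

\begin{lemma}\label{strange}
Let $\eta\neq0$. For general $\theta$, the pair $(\eta,\eta)$ is not $\theta$-balanced.
\end{lemma}

\begin{proof}
On the locus where $\theta$ has reduced divisor, being balanced is a closed condition on $(\theta,\eta)$. Suppose that it holds for the given $\eta$ and all such $\theta$. Then $g\geq4$ by Lemma \ref{balanced}. The canonical image $\Gamma\subset\BP^{g-1}$ of $C$ is a smooth curve not contained in a plane, and $C\to\Gamma$ is separable since $p$ is odd.

Consider the pairs $(x,y)$ of points of $C$ with distinct images in $\Gamma$, at which $\eta$ does not vanish and $C\to\Gamma$ is \'etale. The triples $(x,y,\theta)$ with $\theta(x)=\theta(y)=0$ form a vector bundle over the variety of these pairs, hence an irreducible variety. On its non-empty open subset where $\theta$ has reduced divisor we have, in local coordinates,
$$\eta(x)^2\,\theta'(y)=\eta(y)^2\,\theta'(x).$$
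This relation therefore holds for all triples. So the four linear conditions $\theta(x)=\theta'(x)=\theta(y)=\theta'(y)=0$ are dependent, which means that the tangent lines of $\Gamma$ at $x$ and $y$ meet.

Thus any two tangent lines of $\Gamma$ meet. As they are not all coplanar, they have a common point. This contradicts Samuel's theorem \cite[IV.3.9]{Ha} that the only smooth curves with this property are lines, and conics in characteristic $2$.
\end{proof}

\begin{proposition}\label{radical}
For general $\theta$ and general $S\in\Sigma(\theta)$, the radical of $Q_S|_B$ is $B\cap k\theta$.
\end{proposition}

\begin{proof}
We choose $\theta$ with reduced divisor and such that $\theta\notin B$, unless $B=H^0(C,K)$. If $B=k\eta_0$ is a line, we also require that $(\eta_0,\eta_0)$ is not $\theta$-balanced, as we may by Lemma \ref{strange}.

Suppose that the radical is larger than $B\cap k\theta$ for general $S$. If $Q_S|_B$ has maximal rank, then by Lemma \ref{rank} all the forms $Q_{S'}$ vanish on its radical. So the radical contains some $\eta\notin k\theta$ with $(\eta,\eta)$ $\theta$-balanced. By Lemma \ref{balanced} there are only finitely many possibilities for $\eta$, up to scalars and modulo $k\theta$. Each of them imposes a linear condition on $S$. Hence one such $\eta\in B$ lies in the radical of $Q_S|_B$ for all $S$.

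Lemma \ref{balanced} now gives $g\geq4$ and $B\subset k\eta+k\theta$. Therefore $B\neq H^0(C,K)$, so $\theta\notin B$, and so $B=k\eta$. This contradicts the choice of $\theta$.
\end{proof}

\section{A degeneration of cameral curves}\label{s.cameral}

In this section and the next, either $G$ is semisimple and $p\nmid|W|$, or $G={\rm GL}_n$ and $p$ is odd. Let $\ft=X_*\otimes k$, and let $\Phi$ be the root system, with irreducible components $\Phi^1,\dots,\Phi^m$. We use the following standard facts.

\smallskip

\noindent$\bullet$ The simple roots are linearly independent on $\ft$, with common kernel $\ft^W$. Distinct positive roots are not proportional on $\ft$. If $w\in W$ is neither $1$ nor a reflection $s_\alpha$, then $\ft^w$ has codimension $\geq2$.

\smallskip

\noindent$\bullet$ There is a non-degenerate $W$-invariant symmetric form $(\,,\,)$ on $\ft$, defined over $\BF_p$. The decomposition $\ft=k\alpha^\vee\oplus\ker\alpha$ is orthogonal. Writing $t^\flat$ for the component of $t$ in $\ker\alpha$, we have
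\begin{equation}\label{form}
(t_1,t_2)=c_\alpha\,\alpha(t_1)\alpha(t_2)+(t_1^\flat,t_2^\flat),\qquad c_\alpha\in k^\times .
\end{equation}

\noindent$\bullet$ The ring $k[\ft]^W$ is a polynomial ring in homogeneous elements $I_i$ of degrees $d_i$, and $\ft\to\ft/W$ is finite flat.

\smallskip

\noindent For ${\rm GL}_n$ these are clear. In the semisimple case, the first holds because dimensions of invariants under subgroups of $W$ do not change on reduction modulo $p$. For the second, take the form on the coroot lattice for which short coroots have norm $2$; the primes dividing its discriminant divide $|W|$. The third is \cite[V.5.5]{Bou}.

For $a=(a_i)\in\CA$, the cameral curve $Y_a$ is the subscheme of the total space of $\ft\otimes K$ defined by the equations $I_i=a_i$. It is finite flat over $C$. For a $\ft$-valued differential $\eta$ we write $\eta_\alpha=\alpha(\eta)$.

We fix a general $\theta\in H^0(C,K)\otimes\ft$. By section \ref{s.exact}, and since $K$ is base point free, it has the following properties.

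\smallskip

\noindent (1) For each $\alpha>0$, the divisor $Z_\alpha$ of $\theta_\alpha$ is reduced, and Proposition \ref{radical} holds for $\theta_\alpha$.

\noindent (2) For distinct $\alpha,\beta>0$, the pair $(\theta_\alpha,\theta_\alpha)$ is not $\theta_\beta$-balanced.

\noindent (3) The $Z_\alpha$ are disjoint. The stabilizer of $\theta(x)$ in $W$ is $\{1,s_\alpha\}$ for $x\in Z_\alpha$, and is trivial for $x\in U:=C\setminus\bigcup Z_\alpha$.

\smallskip

\noindent If $G$ is semisimple, let $\theta^j$ be the component of $\theta$ in the summand of $\ft$ belonging to $\Phi^j$. For ${\rm GL}_n$ put $\theta^1=\theta$. For $S=(S_\alpha)\in\prod_{\alpha>0}\Sigma(\theta_\alpha)$ we define a form on $B\otimes\ft$ by
$$\mathbf Q_S(\eta,\psi)=\sum_{\alpha>0}c_\alpha\,Q_{S_\alpha}(\eta_\alpha,\psi_\alpha),$$
where $Q_{S_\alpha}$ is formed with $\theta_\alpha$.

\begin{proposition}\label{choice}
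A general $S$ has the following properties.

\noindent (i) All coordinates $S_{\alpha,x}$ are non-zero.

\noindent (ii) For each $j$ we have $\sum_{\alpha\in\Phi^j,\,\alpha>0}c_\alpha\sum_{x\in Z_\alpha}S_{\alpha,x}^2\neq0$.

\noindent (iii) The radical of $\mathbf Q_S$ is $B\otimes\ft^W$ if $C$ is not superspecial, and is $B\otimes\ft^W+\sum_jk\theta^j$ if $C$ is superspecial.
\end{proposition}

\begin{proof}
The space named in (iii) always lies in the radical. So all three conditions are open, and it suffices to see that each can be satisfied. For (i) use $|Z_\alpha|\geq2$. For (ii) take one $S_\alpha$ equal to $(1,-1,0,\dots,0)$ and the others zero.

For (iii), first take $S_\alpha$ general for simple $\alpha$, and zero otherwise. By Proposition \ref{radical}, the radical is then
$$N=\{\eta\in B\otimes\ft\mid\eta_\alpha\in B\cap k\theta_\alpha\text{ for all simple }\alpha\}.$$
If $C$ is not superspecial, then $\theta_\alpha\notin B$ and $N=B\otimes\ft^W$, as required.

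If $C$ is superspecial, write $\eta_\alpha=b_\alpha\theta_\alpha$ for $\eta\in N$ and $\alpha$ simple. For adjacent simple roots $\alpha,\alpha'$, the sum $\beta=\alpha+\alpha'$ is a root, and $\eta_\beta\equiv(b_\alpha-b_{\alpha'})\theta_\alpha$ modulo $k\theta_\beta$. By (2) there is an $S'$, supported on these roots $\beta$, such that
$$\mathbf Q_{S'}(\eta,\eta)=\sum_{\{\alpha,\alpha'\}}e_{\alpha\alpha'}\,(b_\alpha-b_{\alpha'})^2\quad\text{for }\eta\in N,\qquad e_{\alpha\alpha'}\neq0 .$$
The sum runs over the edges of the Dynkin diagram, which is a forest. So the radical of $\mathbf Q_{S'}|_N$ consists of those $\eta$ for which $b_\alpha$ is constant on each component. This is $B\otimes\ft^W+\sum_jk\theta^j$, and we conclude by Lemma \ref{rank}.
\end{proof}

We fix such an $S$. Since $\sum_xS_{\alpha,x}=0$, there is a differential with simple poles on $Z_\alpha$ and residues $S_{\alpha,x}$. We write it as $\mu_\alpha/\theta_\alpha$ with $\mu_\alpha\in H^0(C,K^2)$.

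Being $s_\alpha$-invariant, $I_i(t)$ is a polynomial in $\alpha(t)^2$ and $t^\flat$. Let $I_{i,\alpha}$ be its partial derivative with respect to the variable $\alpha(t)^2$. This is a homogeneous polynomial of degree $d_i-2$ on $\ft$. Put $R=k[[\epsilon]]$ and
$$a_i=I_i(\theta)+\epsilon\sum_{\alpha>0}\mu_\alpha\,I_{i,\alpha}(\theta).$$
Let $\CY\to\Spec R$ be the cameral curve of $a\in\CA(R)$. Its special fiber $Y_0$ is the union of the sections $w\theta(C)$, $w\in W$. By (3), $\CY$ is \'etale over $C_R$ at the points of $Y_0$ above $U$. The next lemma describes the remaining points.

\begin{lemma}\label{local}
Let $x\in Z_\alpha$, let $z$ be a local parameter at $x$, and trivialize $K$ by $dz$. The complete local ring of $\CY$ at $\theta(x)$ is $k[[z,\epsilon]][y]/(y^2-q)$, where $y$ is the function $\alpha(t)$ and
$$q=\theta_\alpha^2+\epsilon q_1+\epsilon^2q_2+\cdots,\qquad q_l\in k[[z]],\quad q_1(0)=S_{\alpha,x}\,\theta_\alpha'(0).$$
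The curve $Y_0$ is nodal, and the generic fiber of $\CY$ is smooth.
\end{lemma}

\begin{proof}
The quotient $\ft/\langle s_\alpha\rangle$ has coordinates $(y^2,t^\flat)$, and by (3) it is \'etale over $\ft/W$ at the image of $\theta(x)$. So $a$ has a unique lift to a $k[[z,\epsilon]]$-point of $\ft/\langle s_\alpha\rangle$ reducing to $\theta$ modulo $\epsilon$. Let $q$ be its first coordinate. This gives the local ring.

To compute $q_1(0)$, consider
$$\lambda=\theta+\epsilon\sum_{\beta>0}\frac{\mu_\beta}{4\theta_\beta}\,\beta^\vee .$$
The summand of index $\beta$ changes $\beta(t)^2$ by $\epsilon\mu_\beta$ to first order, and does not change the component in $\ker\beta$. Hence $I_i(\lambda)\equiv a_i$ modulo $\epsilon^2$. Modulo $\epsilon^2$, both $\alpha(\lambda)^2$ and the component of $\lambda$ in $\ker\alpha$ are regular at $x$, so they are the coordinates of the lift. Therefore $q_1(0)=\mu_\alpha(0)=S_{\alpha,x}\theta_\alpha'(0)$.

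In particular $q_1(0)\neq0$, so $y$, $q$ and $\partial_zq$ generate the maximal ideal. Thus the non-smooth locus of the proper morphism $\CY\to\Spec R$ consists only of the nodes of $Y_0$.
\end{proof}

\section{The general fiber of the Hitchin system}\label{s.hitchin}

We deduce Theorem \ref{thA} from the following statement.

\begin{theorem}\label{main}
For general $a\in\CA$ the curve $Y_a$ is smooth, and every exact element of $(H^0(Y_a,\Omega^1)\otimes\ft)^W$ is the pull-back of an element of $B\otimes\ft^W$.
\end{theorem}

\begin{proof}
On the open subset of $\CA$ where $Y_a$ is smooth, the space in question is the fiberwise kernel of a map of vector bundles. So its dimension is upper semi-continuous. It therefore suffices to bound the dimension of the corresponding space $E$ for the generic fiber of $\CY$ by $\dim B\otimes\ft^W$.

Let $E_R$ be the lattice of those $\omega\in E$ that extend to sections of $\omega_{\CY/R}\otimes\ft$. The formal completion of $\CY$ along $\theta(U)$ is that of $U_R$. Restricting to it, we get an expansion
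$$\omega=\omega_0+\epsilon\omega_1+\epsilon^2\omega_2+\cdots,\qquad\omega_l\in H^0(U,K)\otimes\ft ,$$
and each $\omega_l$ is exact. The map $\omega\mapsto\omega_0$ is injective on $E_R/\epsilon E_R$, because $Y_0$ is reduced and $W$ permutes its components transitively. So we have to prove that $\omega_0\in B\otimes\ft^W$.

\smallskip

\emph{Local expansions.} Let $x\in Z_\alpha$, and use the notation of Lemma \ref{local}. The dualizing sheaf is generated by $dz/y$, and $s_\alpha$ acts by $y\mapsto-y$. Since $\omega$ is invariant, its component in $\ker\alpha$ lies in $k[[z,\epsilon]]dz\otimes\ker\alpha$, and $\alpha(\omega)=s\,dz/y$ with $s=\sum\epsilon^ls_l\in k[[z,\epsilon]]$. On the branch $\theta$ we have $y=\sqrt q=\theta_\alpha+\cdots\in k((z))[[\epsilon]]$. Omitting $dz$, we find
\begin{equation}\label{expand}
\begin{aligned}
\alpha(\omega_0)&=\frac{s_0}{\theta_\alpha},\qquad
\alpha(\omega_1)=\frac{s_1}{\theta_\alpha}-\frac{s_0q_1}{2\theta_\alpha^3},\\
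\alpha(\omega_2)&=\frac{s_2}{\theta_\alpha}-\frac{s_1q_1+s_0q_2}{2\theta_\alpha^3}+\frac{3s_0q_1^2}{8\theta_\alpha^5}.
\end{aligned}
\end{equation}
An exact differential has no residues, so $\omega_0$ is regular. Thus $\eta:=\omega_0$ lies in $B\otimes\ft$, and $s_0=\theta_\alpha\eta_\alpha$.

Let $\psi\in B\otimes\ft$, and let $u_x$ be a local primitive of $\psi$ vanishing at $x$. Apply Lemma \ref{residue} to the coordinates of $\psi$ and $\omega_l$. In view of \eqref{form}, we obtain
\begin{equation}\label{sum}
\sum_{\alpha>0}c_\alpha\sum_{x\in Z_\alpha}\Res_x\big(\alpha(u_x)\,\alpha(\omega_l)\big)=0\qquad\text{for all }l.
\end{equation}

\smallskip

\emph{The first order.} We have $\alpha(u_x)=\psi_\alpha(0)z+O(z^2)$. By \eqref{expand}, the residue in \eqref{sum} for $l=1$ is
$$-\frac{\psi_\alpha(0)\,\eta_\alpha(0)\,q_1(0)}{2\,\theta_\alpha'(0)^2}
=-\frac12\,S_{\alpha,x}\Res_x\frac{\eta_\alpha\psi_\alpha}{\theta_\alpha}.$$
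Hence $\mathbf Q_S(\eta,\psi)=0$ for all $\psi$. If $C$ is not superspecial, Proposition \ref{choice} (iii) finishes the proof.

\smallskip

\emph{The second order.} Let $C$ be superspecial. Then $\eta\equiv\sum b_j\theta^j$ modulo $B\otimes\ft^W$, and we must show that each $b_j$ is zero. Let $\alpha\in\Phi^j$ and $x\in Z_\alpha$. Then $s_0=b_j\theta_\alpha^2$, so
$$\alpha(\omega_1)=\frac{s_1-b_jq_1/2}{\theta_\alpha}.$$
This has no residue, hence $s_1(0)=b_jq_1(0)/2$. By \eqref{expand}, $\alpha(\omega_2)$ has a pole of order at most $3$, and its coefficient of $z^{-3}$ is
$$b_j\Big(-\frac14+\frac38\Big)\frac{q_1(0)^2}{\theta_\alpha'(0)^3}=\frac{b_j\,S_{\alpha,x}^2}{8\,\theta_\alpha'(0)} .$$
Now take $\psi=\theta^j$, which is exact. Then $\alpha(u_x)=\theta_\alpha'(0)z^2/2+O(z^3)$ for $\alpha\in\Phi^j$, and we may take $\alpha(u_x)=0$ for the other roots. So \eqref{sum} for $l=2$ reads
$$\frac{b_j}{16}\sum_{\alpha\in\Phi^j,\,\alpha>0}c_\alpha\sum_{x\in Z_\alpha}S_{\alpha,x}^2=0 .$$
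By Proposition \ref{choice} (ii), $b_j=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
(i) Since $p\nmid|W|$, the cotangent space of $P_a$ is $(H^0(Y_a,\Omega^1)\otimes\ft)^W$, where $\ft$ is identified with its dual by $(\,,\,)$. Since $\ft^W=0$, Theorem \ref{main} says that the Cartier operator is injective on this space. So $P_a$ is ordinary.

(ii) The $n$ coordinate projections $\pi_i:Y_a\to C_a$ are finite, flat and generically \'etale. Hence $C_a$ is smooth when $Y_a$ is. If $\phi$ is an exact regular differential on $C_a$, then $(\pi_i^*\phi)_i$ is exact and $W$-invariant. By Theorem \ref{main}, $\phi$ comes from $C$. So the $a$-numbers agree. If $p\nmid n$, then $\Jac(C_a)[p]$ is the product of $\Jac(C)[p]$ and the $p$-torsion of the Prym variety. The latter therefore has $a$-number zero.
\end{proof}

\section{Divisors on Frobenius split varieties}\label{s.split}

In this section $p$ is arbitrary. We first recall the form of Wiebe's lemma \cite{Wi} that we need.

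\begin{lemma}\label{wiebe}
Let $M$ be an $N\times N$ matrix over $k[v_1,\dots,v_N]$, and let $\gamma\in k$. Suppose that $\sum_jM_{ij}v_j=\gamma v_i^p$ for all $i$. Then
$$\det M\equiv\gamma^N(v_1\cdots v_N)^{p-1}\pmod{v_1^p,\dots,v_N^p}.$$
\end{lemma}

\begin{proof}
View the rows $\rho_i$ of $M$ as elements of degree one in the Koszul complex of $(v_1,\dots,v_N)$, with differential $\iota$. Then $\iota\rho_i=\gamma v_i^p$. If $\rho_1'$ is another element with $\iota\rho_1'=\gamma v_1^p$, then $\rho_1-\rho_1'=\iota\sigma$ with $\sigma$ of degree two. Applying $\iota$ to $\sigma\wedge\rho_2\wedge\dots\wedge\rho_N=0$ shows that
$$(\rho_1-\rho_1')\wedge\rho_2\wedge\dots\wedge\rho_N\equiv0\pmod{v_2^p,\dots,v_N^p}.$$
So we may replace the rows of $M$ one at a time by those of ${\rm diag}(\gamma v_i^{p-1})$, without changing the class of the determinant.
\end{proof}

Let $X$ be smooth, projective and connected of dimension $n$. We write $\Tr$ for the Cartier operator on rational $n$-forms. For a line bundle $L$ it induces a $p^{-1}$-linear map $H^0(X,\omega_X\otimes L^p)\to V:=H^0(X,\omega_X\otimes L)$. For a non-zero $f\in H^0(X,L)$ we define
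$$h_f:V\to V,\qquad h_f(s)=\Tr(f^{p-1}s)=f\Tr(s/f).$$
Under Serre duality, $h_f$ is the transpose of the operator $f^{p-1}F$ on $H^n(X,L^{-1})$, where $F$ is the Frobenius.

For a non-zero $\tau\in H^0(X,\omega_X^{-1})$, the function $c(\tau)=\tau\Tr(\tau^{-1})$ is regular, hence constant. It is non-zero exactly when a multiple of $\tau^{p-1}$ is a Frobenius splitting of $X$, cf.\ \cite[\S1.3]{BK}.

\begin{proposition}\label{coefficient}
Let $e_1,\dots,e_N$ be a basis of $V$, and put $f=\tau\sum v_ie_i$. Write $h_f(e_j)=\sum_iM_{ij}^{1/p}e_i$. Then $\det M$ is a homogeneous polynomial of degree $N(p-1)$ in the $v_i$, in which $(v_1\cdots v_N)^{p-1}$ has coefficient $c(\tau)^{pN}$.
\end{proposition}

\begin{proof}
Each $M_{ij}$ is a $k$-linear function of $f^{p-1}$, hence a form of degree $p-1$ in the $v_i$. Put $v=\sum v_ie_i$. Then
$$h_f(v)=\tau v\Tr(\tau^{-1})=c(\tau)\,v .$$
Taking $p$-th powers of the coordinates gives $\sum_jM_{ij}v_j=c(\tau)^pv_i^p$. Now apply Lemma \ref{wiebe}.
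\end{proof}

\begin{proof}[Proof of Theorem \ref{thB}]
In both cases there is a $\tau$ with $c(\tau)\neq0$. In case (a) take a trivialization of $\omega_X^{-1}$. In case (b) a splitting is itself a section of $\omega_X^{1-p}=\omega_X^{-1}$.

Since $X$ is Frobenius split, $F$ is bijective on all $H^i(X,\CO_X)$, and $H^i(X,L^{-1})=0$ for $i<n$ \cite[Theorem 1.2.9]{BK}. By Proposition \ref{coefficient}, the operator $f^{p-1}F$ is bijective on $H^n(X,L^{-1})$ for some $f$, hence for general $f$. (If $V=0$ this holds for every $f$.) Let $Y$ be the divisor of such an $f$. The operators $f^{p-1}F$, $F$, $F$ form an endomorphism of the exact sequence
$$0\to L^{-1}\to\CO_X\to\CO_Y\to0 .$$
By the five lemma, $F$ is bijective on all $H^i(Y,\CO_Y)$.

For smooth $Y$, this says that the sheaf $B_Y^1$ of exact $1$-forms has no cohomology. If $Y$ is a surface, the same then holds for its Serre dual $B_Y^2$. So for $n\leq3$ all $H^i(Y,B_Y^j)$ vanish, which is the definition of ordinarity \cite{Il}.
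\end{proof}

\begin{remark}
The proof applies to any $X$ carrying a section $\tau$ with $c(\tau)\neq0$. It also shows that
$$\sum_{v\in\BF_p^N}\det M(v)=(-1)^Nc(\tau)^{pN}\neq0 ,$$
because every other monomial of degree $N(p-1)$ has an exponent less than $p-1$. So if $X$, $L$ and $\tau$ are defined over a finite field, however small, then $|L|$ has a member $Y$ over that field with $F$ bijective on all $H^i(Y,\CO_Y)$. This member may be singular.
\end{remark}

\section{K3 surfaces in large characteristic}\label{s.k3}

Theorem \ref{thC} is the case $P(m)=(g-1)m^2+2$, $r=g$ of the following statement.

\begin{proposition}\label{large}
Fix an integer $r$ and a polynomial $P$. For all sufficiently large $p$, every smooth connected surface $X\subset\BP^r_k$ with Hilbert polynomial $P$ and $H^1(X,\CO_X)=0$ has an ordinary general hyperplane section.
\end{proposition}

\begin{proof}
Let $T$ be the open subscheme of the Hilbert scheme over $\BZ$ which parametrizes these surfaces. It is of finite type. Let $S\to T$ be the smooth morphism which parametrizes their smooth hyperplane sections. Let $\CH$ be the first de Rham cohomology of the universal curve over $S$. It carries a symplectic form, a Hodge subbundle $\Fil$, and the Gauss--Manin connection relative to $T$. Let $\CG\to S$ be the bundle of Lagrangian subspaces of $\CH$.

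After inverting $n!$, Taylor's formula trivializes $\CH$ on the $n$-th infinitesimal neighbourhood of a point $s$ in its fiber over $T$. For $(s,\Lambda)\in\CG$ we obtain on this neighbourhood a map of vector bundles of equal rank
$$\Fil\to(\CH_s/\Lambda)\otimes\CO .$$
Let $Z_n\subset\CG[1/n!]$ be the closed subscheme where its determinant vanishes identically.

We claim that $Z_n\otimes\BQ$ is empty for some $n$. Otherwise this decreasing sequence of closed subschemes has a common complex point $(s,\Lambda)$. By analytic continuation, $\gamma(\Fil_s)\cap\Lambda\neq0$ for all $\gamma$ in the monodromy group of the hyperplane sections of the corresponding complex surface. Since this surface has $b_1=0$, all of $\CH_s$ is vanishing cohomology. So the monodromy group is Zariski dense in ${\rm Sp}(\CH_s)$ \cite[Th\'eor\`eme 4.4.1]{De}. Then every Lagrangian subspace meets $\Lambda$, which is absurd.

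For this $n$, the scheme $Z_n$ has points in only finitely many characteristics. Let $p>n$ be none of them, and let $X$ be a surface in characteristic $p$. On the fiber of $S$ over $X$, the conjugate filtration is a horizontal Lagrangian subbundle $\CN\subset\CH$, and the curve at $s$ is ordinary if and only if $\Fil_s\cap\CN_s=0$ \cite[\S2.3]{Ka}. Being horizontal, $\CN$ is constant in the Taylor trivializations. So if no smooth hyperplane section of $X$ were ordinary, $(s,\CN_s)$ would be a point of $Z_n$. This is a contradiction.
\end{proof}

\begin{remark}\label{fermat}
The Fermat quartic surface in characteristic $3$ has no ordinary plane section. Indeed, a plane section has an equation $f=\sum a_{ij}x_i^3x_j$. The entries of its Hasse--Witt matrix are coefficients in $f^2$ of monomials whose exponents are congruent to a permutation of $(1,2,2)$ modulo $3$. No such monomial occurs in $f^2$.
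\end{remark}

\section{Application to indigenous bundles}\label{s.indigenous}

We return to the curve $C$, with $p$ odd, and recall some facts from \cite[Ch.~I, II]{Mo}. The indigenous bundles on $C$ form an affine space under $H^0(C,K^2)$. In an \'etale coordinate $z$, such a bundle is given by an operator
$$D=\partial_z+A,\qquad A=\begin{pmatrix}0&q\\1&0\end{pmatrix},$$
and $s\,(dz)^2$ acts by $q\mapsto q+s$. The $p$-curvature $\Psi=D^p$ is a matrix of functions. The expression $\frac12\tr(\Psi^2)(dz)^{2p}$ descends to a quadratic differential on the Frobenius twist $C^{(p)}$. Up to a non-zero constant, this defines Mochizuki's \emph{Verschiebung} $\mathcal V$, a morphism between affine spaces of dimension $3g-3$. He proves that it is finite and flat of degree $p^{3g-3}$.

\begin{theorem}
For every curve $C$, the morphism $\mathcal V$ is generically \'etale.
\end{theorem}

\begin{proof}
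A variation $\delta A=\left(\begin{smallmatrix}0&s\\0&0\end{smallmatrix}\right)$ changes $\Psi$ to first order by $(\ad D)^{p-1}(\delta A)$. Since $\Psi$ commutes with $D$, we have $\tr(\Psi\,[D,M])=\partial_z\tr(\Psi M)$ for every matrix $M$. Hence
$$d\mathcal V(s)=\partial_z^{p-1}(\Psi_{21}\,s).$$
The entry $\Psi_{21}$ is a polynomial in $q$ and its derivatives. It is homogeneous of weight $p-1$ when the $i$-th derivative of $q$ has weight $i+2$. Since $A^p=q^{(p-1)/2}A$, it equals $q^{(p-1)/2}$ plus terms of lower degree.

Choose a base point, and thereby identify the source of $\mathcal V$ with $H^0(C,K^2)$. Then $d\mathcal V$ is a polynomial function of $q\in H^0(C,K^2)$, and its homogeneous part of top degree is
$$s\longmapsto\partial_z^{p-1}\big(q^{(p-1)/2}s\big).$$
The kernel of this map consists of those $s$ for which the regular anti-invariant differential $s\,dz/y=y^{-p}q^{(p-1)/2}s\,dz$ on the curve $y^2=q$ is exact. By Theorem \ref{main} for ${\rm SL}_2$, this kernel is zero for general $q$. So $\det d\mathcal V$ is a non-zero polynomial.
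\end{proof}

\begin{corollary}
On every curve $C$, a general quadratic differential on $C^{(p)}$ is the image under $\mathcal V$ of exactly $p^{3g-3}$ distinct indigenous bundles.\qed
\end{corollary}

\begin{thebibliography}{Bou}

\bibitem[AS]{AS} A. Adolphson, S. Sperber, \emph{$A$-hypergeometric series and the Hasse--Witt matrix of a hypersurface}, Finite Fields Appl. 41 (2016), 55--63.

\bibitem[Bl]{Bl} R. Blache, \emph{Generic ordinarity for abelian coverings of the projective line}, arXiv:2607.21033.

\bibitem[Bou]{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Ch. IV--VI, Hermann, 1968.

\bibitem[Bo]{Bo} I. Bouw, \emph{The $p$-rank of ramified covers of curves}, Compositio Math. 126 (2001), 295--322.

\bibitem[BK]{BK} M. Brion, S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Birkh\"auser, 2005.

\bibitem[De]{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980), 137--252.

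\bibitem[DG]{DG} R. Donagi, D. Gaitsgory, \emph{The gerbe of Higgs bundles}, Transform. Groups 7 (2002), 109--153.

\bibitem[Fa]{Fa} J. Fay, \emph{Theta functions on Riemann surfaces}, Lecture Notes in Math. 352, Springer, 1973.

\bibitem[Fl]{Fl} H. Flanders, \emph{On spaces of linear transformations with bounded rank}, J. London Math. Soc. 37 (1962), 10--16.

\bibitem[Ha]{Ha} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.

\bibitem[Hi]{Hi} N. Hitchin, \emph{Stable bundles and integrable systems}, Duke Math. J. 54 (1987), 91--114.

\bibitem[Ig]{Ig} J. Igusa, \emph{Class number of a definite quaternion with prime discriminant}, Proc. Nat. Acad. Sci. USA 44 (1958), 312--314.

\bibitem[Il]{Il} L. Illusie, \emph{Ordinarit\'e des intersections compl\`etes g\'en\'erales}, The Grothendieck Festschrift, Vol. II, Birkh\"auser, 1990.

\bibitem[Ka]{Ka} N. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972), 1--118.

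\bibitem[Ko]{Ko} N. Koblitz, \emph{$p$-adic variation of the zeta-function over families of varieties defined over finite fields}, Compositio Math. 31 (1975), 119--218.

\bibitem[Mo]{Mo} S. Mochizuki, \emph{A theory of ordinary $p$-adic curves}, Publ. RIMS 32 (1996), 957--1152.

\bibitem[Na]{Na} S. Nakajima, \emph{On generalized Hasse--Witt invariants of an algebraic curve}, Adv. Stud. Pure Math. 2 (1983), 69--88.

\bibitem[OP]{OP} E. Ozman, R. Pries, \emph{Ordinary and almost ordinary Prym varieties}, arXiv:1502.05959.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Rev\^etements des courbes en caract\'eristique $p>0$ et ordinarit\'e}, Compositio Math. 123 (2000), 73--88.

\bibitem[Wi]{Wi} H. Wiebe, \emph{\"Uber homologische Invarianten lokaler Ringe}, Math. Ann. 179 (1969), 257--274.

\bibitem[Zh]{Zh} H. J. Zhu, \emph{Construction of generically ordinary families of hyperelliptic curves}, arXiv:2606.31783.

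\end{thebibliography}

\end{document}
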